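\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rm}{\mathrm{Rm}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Uniqueness of rapidly rotating Kerr instantons]{Uniqueness of rapidly rotating Kerr instantons without symmetry assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Kerr instanton with sufficiently large rotation parameter is determined, among all asymptotically flat Ricci-flat metrics on $\R^2\times S^2$, by its mass and by the period and twist of its end. No Killing field, curvature condition or closeness to Kerr is assumed. This establishes Riemannian black hole uniqueness on $\R^2\times S^2$ for an open set of asymptotic data.

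The proof shows that an instanton with such data contains a region close to Taub-NUT, and propagates Wu's condition $\det W^+>0$ from that region to the whole manifold.
\end{abstract}

\maketitle

\section{Introduction}

By a gravitational instanton we mean a complete, non-compact, Ricci-flat 4-manifold with square integrable curvature. The Riemannian analogue of the black hole uniqueness conjecture \cite{Lapedes} asserted that the only non-flat, asymptotically flat (AF) instantons are the Kerr metrics on $\R^2\times S^2$. Chen and Teo \cite{CTeo} found a counterexample, and Li and Sun \cite{LS} found infinitely many more. All of these live on other manifolds, so the question remains whether every AF instanton on $\R^2\times S^2$ is Kerr.

The known answers need one of three kinds of additional hypothesis. The first is symmetry: Aksteiner, Andersson, Dahl, Nilsson and Simon \cite{AADNS} proved uniqueness in the presence of a circle action with bounded orbits. The second is a pointwise condition on the curvature. Hermitian AF instantons were classified by Biquard and Gauduchon \cite{BG} and by Li \cite{Li}. Following Wu \cite{Wu} and LeBrun \cite{LeBrun}, the Hermitian property can be deduced from $\det W^+>0$ \cite{BGL}, or from simplicity of the largest eigenvalue of $W^+$ \cite{CD}. The third is closeness to a known solution. Biquard, Gauduchon and LeBrun \cite{BGL} proved local rigidity of Kerr in a weighted norm, and Andersson and Araneda \cite{AA} proved infinitesimal rigidity.

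Uniqueness theorems free of such hypotheses are available for half-flat instantons, where the topology forces equality in a Hitchin-Thorpe inequality \cite{Nakajima,CL}. For instance, Li and Zhang \cite{LZ} have recently shown that a complete Ricci-flat metric on $\R^4$ is flat or Taub-NUT; see also Ozuch \cite{Ozuch}. On $\R^2\times S^2$ the Hitchin-Thorpe inequality is strict, and this method does not apply.

An AF instanton on $\R^2\times S^2$ has a mass $m$, a period $\beta$, and a twist angle $\theta\in[0,2\pi]$, which measures the holonomy of the spin connection at infinity; see section \ref{sec:prelim}. For the Kerr instanton with parameters $m>0$ and $a\geq0$,
\begin{equation}\label{kerr}
\beta=4\pi m\Big(1+\frac{m}{\sqrt{m^2+a^2}}\Big),\qquad
\theta=2\pi\Big(1-\frac{a}{\sqrt{m^2+a^2}}\Big).
\end{equation}
Thus $m<\beta/4\pi$, and $\theta\to0$ as $a/m\to\infty$. Our main result is the following.

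\begin{thm}\label{main}
For every $\Lambda>0$ there is $\varepsilon>0$ with the following property. Let $(M,g)$ be an AF gravitational instanton, with $M$ homeomorphic to $\R^2\times S^2$. If $m\leq\Lambda\beta$ and $\theta\leq\varepsilon$, then $(M,g)$ is a Kerr instanton.
\end{thm}

By \eqref{kerr}, a Kerr instanton is determined by $\beta$ and $\theta$. Taking $\Lambda=1/4\pi$ therefore gives a no-hair theorem.

\begin{cor}
There is a constant $a_0$ such that an AF instanton on $\R^2\times S^2$ with the same mass, period and twist as a Kerr instanton with $a\geq a_0m$ is isometric to it.
\end{cor}

To our knowledge, this is the first uniqueness theorem for an instanton of holonomy $SO(4)$ whose hypotheses concern only the topology and the data at infinity. It does not settle the full conjecture. The constant $\varepsilon$ comes from a compactness argument and is not explicit, and the case of large twist, which includes Schwarzschild, remains open.

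The proof is guided by the fact that, as $a/m\to\infty$, Kerr separates into two oppositely oriented Taub-NUT spaces, cf.\ \cite{LS}. Section \ref{sec:identities} contains two divergence identities. In section \ref{sec:large} we use them to show that an arbitrary sequence of instantons with bounded $m/\beta$ and $\theta\to0$ also degenerates into Taub-NUT spaces. This does not place the sequence in a neighbourhood to which \cite{BGL} applies, since $W^+$ tends to zero away from one of the pieces. In section \ref{sec:unique} we determine the leading part of $W^+$ at every scale, deduce that $\det W^+>0$, and prove Theorem \ref{main}.

\section{Two divergence identities}\label{sec:identities}

\subsection{Preliminaries}\label{sec:prelim}
Write $\R^4=\R^3\times\R$, with coordinates $(x,\tau)$, Euclidean metric $g_0$, and $r=|x|$. Let
\[
\gamma(x,\tau)=(R_\theta x,\tau+\beta),
\]
where $\beta>0$ and $R_\theta$ is the rotation by $\theta$ about the $x^3$-axis. An instanton is \emph{AF} if the complement of a compact set is identified with $\{r>R\}/\la\gamma\ra$ in such a way that $g=g_0+O(r^{-1})$. In asymptotic expansions, each derivative is understood to gain a factor $r^{-1}$.

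Throughout, $M$ is homeomorphic to $\R^2\times S^2$, so it has a unique spin structure. This determines a lift of $R_\theta$ to spinors. After a reflection, we can choose $\theta\in[0,2\pi]$ so that the lift has eigenvalues $e^{\pm i\theta/2}$. This $\theta$ is the \emph{twist}. Both $\beta$ and $\theta$ are isometry invariants, determined by the limiting length and spin holonomy of the shortest geodesic loops at infinity.

The Gauss-Bonnet and signature formulas give
\begin{equation}\label{energy}
\int_M|W^+|^2=\int_M|W^-|^2=8\pi^2,
\end{equation}
where $W^\pm$ are regarded as endomorphisms of $\Lambda^2_\pm$. To see this, interpolate between $g$ and $g_0$ on $R\leq r\leq2R$. The resulting errors and the local boundary terms are $O(R^{-1})$. The eta invariant of the boundary vanishes, because $x^3\mapsto-x^3$ is an orientation reversing isometry.

We write $\Delta=g^{ab}\nabla_a\nabla_b$ and $V(x,t)=\operatorname{vol}B(x,t)$. We use freely the Bishop-Gromov inequality, the mean value inequality \cite{LiSchoen}, the Cheng-Yau gradient estimate \cite{CY}, and the Li-Yau estimate \cite{LY} for the Green function,
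\begin{equation}\label{green}
C^{-1}\int_{d(x,y)}^\infty\frac{t\,dt}{V(x,t)}\leq G(x,y)\leq C\int_{d(x,y)}^\infty\frac{t\,dt}{V(x,t)}.
\end{equation}
In particular, if $V(x,t)\geq vt^3$ for all $t\geq\rho$, then
\begin{equation}\label{green2}
G(x,\cdot)\leq\frac{C}{v\rho}\ \text{ outside }B(x,\rho),\qquad
\int_{B(x,\rho)}G(x,\cdot)\leq C\Big(\rho^2+\frac{V(x,\rho)}{v\rho}\Big).
\end{equation}

The \emph{curvature scale} is $s(x)=\sup\{t:|\Rm|\leq t^{-2}\text{ on }B(x,t)\}$. Elliptic estimates at this scale hold with uniform constants, after pulling back by the exponential map. The $\varepsilon$-regularity theorem of Cheeger and Tian \cite[Theorem 0.8]{CT} gives universal constants $\varepsilon_0>0$ and $L\geq1$ such that
\begin{equation}\label{epsreg}
\int_{B(x,Ls(x))}|\Rm|^2\geq\varepsilon_0\qquad\text{for all }x.
\end{equation}

Since $M$ is homeomorphic to an open subset of $S^4$, we have the following standard fact.

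\begin{lemma}\label{noALE}
Let $N$ be a gravitational instanton with Euclidean volume growth, all of whose compact domains embed in $M$. Then $N$ is flat.
\end{lemma}

\begin{proof}
By \cite{BKN}, $N$ is asymptotic to $\R^4/\Gamma$. Then $S^3/\Gamma$ has a locally flat embedding in $S^4$, so $\Gamma$ is trivial, the quaternion group of order $8$, or the binary icosahedral group \cite{CH}. By Mayer-Vietoris, $N$ is a rational homology ball. The Hitchin-Thorpe inequality \cite{Nakajima} thus gives $3|\eta(S^3/\Gamma)|\leq2(1-|\Gamma|^{-1})$. The two non-trivial groups have $|\eta|=3/4$ and $361/180$, and are excluded. Hence $\Gamma$ is trivial, and $N$ is flat by Bishop-Gromov.
\end{proof}

\subsection{The mass}
Extend $x^3$ smoothly to $M$. Then $\Delta x^3=O(r^{-2})$. For a fixed point $o$, the function
\[
z(x)=x^3+\int_M\big(G(x,y)-G(o,y)\big)\,\Delta x^3(y)\,dy
\]
is well defined and harmonic, and $z=x^3+O(\log r)$, by \eqref{green} and the gradient estimate. The first of our two identities is Bochner's formula $\Delta|\nabla z|^2=2|\nabla^2z|^2$. We define the \emph{mass} by
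\begin{equation}\label{mass}
m=\frac1{8\pi\beta}\lim_{R\to\infty}\oint_{r=R}\partial_\nu|\nabla z|^2=\frac1{4\pi\beta}\int_M|\nabla^2z|^2 .
\end{equation}
This is the usual mass: if $g=g_0+\frac{2m}{r}(dx^2-d\tau^2)+O(r^{-1-\delta})$ with $0<\delta<1$, as holds for Kerr, then $|\nabla z|^2=1-2m/r+O(r^{-1-\delta})$. Formulas of this type go back to Bartnik \cite{Bartnik} and Minerbe \cite{MinMass}. Since $|\nabla z|\to1$ at infinity, we also have
\begin{equation}\label{potential}
1-|\nabla z|^2(x)=2\int_MG(x,\cdot)\,|\nabla^2z|^2\geq0 .
\end{equation}

\subsection{Harmonic spinors}
The second identity concerns a pair of Witten spinors \cite{Witten}, and deals with the limiting case $\theta=0$.

\begin{lemma}\label{periodic}
Let $(N,g)$ be a complete Ricci-flat spin 4-manifold with one end $(\R^3\setminus B)\times\R/\ell\mathbb Z$, on which $g=g_0+O(r^{-1+\delta})$ for every $\delta>0$. If the spin structure is periodic along the circle, then $N$ is flat.
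\end{lemma}

\begin{proof}
Below, $\delta>0$ is arbitrarily small. Correct the coordinates by $O(r^\delta)$ so that they are harmonic on the end. Then $h=g-g_0$ satisfies $\Delta_0h=O(r^{-4+\delta})$, so $h_{ab}=c_{ab}/r+O(r^{-2+\delta})$ with $c_{ab}$ constant. The harmonic gauge condition gives $c_{ib}=\frac12(\operatorname{tr}c)\delta_{ib}$ for $i=1,2,3$. Hence, for some constant $\mu$,
\[
g=(1+2\mu/r)\,dx^2+(1-2\mu/r)\,d\tau^2+O(r^{-2+\delta}).
\]

As the spin structure is periodic, there are unit spinors $\Phi^\infty_\pm$ of the two chiralities on the end which are constant in the natural orthonormal frame, with $\Phi_-^\infty=e_\tau\cdot\Phi_+^\infty$. The Dirac operator $D$ maps $(1-\mu/2r)\Phi_\pm^\infty$ to $O(r^{-3+\delta})$. Since $D^2=-\Delta$, we can add $O(r^{-1})$ terms to obtain global spinors with $\Delta\Phi_\pm=0$. Then $|D\Phi_\pm|$ is subharmonic and decays, so $D\Phi_\pm=0$. The added terms have the form $c/r+O(r^{-2+\delta})$, and the Dirac equation forces $c=0$. Thus
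\[
\Phi_\pm=(1-\mu/2r)\Phi_\pm^\infty+O(r^{-2+\delta}).
\]
The functions $f_\pm=|\Phi_\pm|^2$ satisfy $\Delta f_\pm=2|\nabla\Phi_\pm|^2$, so
\begin{equation}\label{witten}
f_\pm\leq1,\qquad 2\int_N|\nabla\Phi_\pm|^2=4\pi\ell\mu .
\end{equation}

Let $q_0=1,q_1,q_2,q_3$ be the standard unit quaternions, acting on spinors by the parallel quaternionic structure. Define vector fields $X_\alpha$ by $\la X_\alpha,v\ra=\la v\cdot\Phi_+,\Phi_-q_\alpha\ra$, using the real inner product. They are divergence free, and $\sum X_\alpha^aX_\alpha^b=f_+f_-g^{ab}$. Since the map $q\mapsto pqp'$ on the quaternions has trace $4\operatorname{Re}p\operatorname{Re}p'$,
\[
\sum|\nabla X_\alpha|^2=4f_-|\nabla\Phi_+|^2+4f_+|\nabla\Phi_-|^2+2\la\nabla f_+,\nabla f_-\ra .
\]
Ricci-flatness gives $\sum\nabla_aX_\alpha^b\nabla_bX_\alpha^a=\nabla_a\nabla_b\sum X_\alpha^aX_\alpha^b=\Delta(f_+f_-)$. Subtracting, and writing $|dX|^2=|\nabla X|^2-\nabla_aX^b\nabla_bX^a$, we obtain
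\begin{equation}\label{bilinear}
\sum|dX_\alpha|^2=2f_-|\nabla\Phi_+|^2+2f_+|\nabla\Phi_-|^2 .
\end{equation}

On the other hand, $X=X_0$ satisfies $\Div(\nabla_XX)=|\nabla_{(a}X_{b)}|^2-\frac12|dX|^2$, and $\nabla_XX=-\mu r^{-2}\partial_r+O(r^{-3+\delta})$. Integration gives $\int|dX_0|^2\geq8\pi\ell\mu$. If $\mu>0$, then $f_\pm<1$ everywhere, and \eqref{witten} and \eqref{bilinear} give $\int|dX_0|^2<8\pi\ell\mu$. So $\mu=0$. Both spinors are then parallel, and the $X_\alpha$ form a parallel frame.
\end{proof}

\section{Large-scale geometry}\label{sec:large}

From now on we scale so that $\beta=1$, and assume $m\leq\Lambda$.

\subsection{A volume bound}
Let $V_0$ denote the volume of balls in the model $\R^4/\la\gamma\ra$. A ball of radius $t$ in $\R^4$ contains at most $2t+1$ points of each orbit. Hence $V_0(x,t)\geq ct^3$ for all $x$ and all $t\geq1$, with $c$ universal. We transport this bound from infinity into $M$.

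\begin{lemma}\label{volume}
There are constants $v,r_0,C_k>0$, depending only on $\Lambda$, such that $V(x,t)\geq vt^3$ for all $x\in M$ and $t\geq r_0$. Wherever $s\geq r_0$, we have $|\nabla z|\geq\frac12$ and
\begin{equation}\label{decay}
1-|\nabla z|^2\leq C_0s^{-1},\qquad
|\nabla^{k+2}z|\leq C_ks^{-\frac32-k},\qquad
|\nabla^k\Rm|\leq C_ks^{-\frac52-k}.
\end{equation}
\end{lemma}

\begin{proof}
In this proof, $c$ and $C$ are universal. The function $s$ is proper. Choose $x_1,x_2,\dots$ successively, with $x_j$ minimizing $s$ among the points $x$ for which $B(x,Ls(x))$ is disjoint from the balls of this form already chosen. By \eqref{energy} and \eqref{epsreg}, this stops after at most a universal number $n$ of steps. Moreover,
\begin{equation}\label{cover}
\text{for each $x$ there is $j$ with } s(x_j)\leq s(x)\text{ and } d(x,x_j)\leq2Ls(x).
\end{equation}

If $v$ is a sufficiently small universal constant, asymptotic flatness gives some $\rho$, depending on $g$, such that
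\begin{equation}\label{induct}
V(x,t)\geq vt^3\qquad\text{for all $x$ and all }t\geq\rho .
\end{equation}
We claim that if \eqref{induct} holds and $\rho$ exceeds some $r_0(v,\Lambda)\geq1$, then $V(x,\rho)\geq v_0\rho^3$ for all $x$, where $v_0$ is universal and independent of $v$. Fix $v\leq v_0/2$. By Bishop-Gromov, \eqref{induct} then holds with $\rho/2$ in place of $\rho$, and by iteration it holds with $\rho=r_0$.

\emph{Step 1: pointwise estimates.} Let $s=s(y)\geq\rho$. The Hessian satisfies $\Delta\nabla^2z=\Rm*\nabla^2z$. The mean value inequality and \eqref{mass} give
\begin{equation}\label{hess}
\sup_{B(y,s/2)}|\nabla^2z|^2\leq\frac{C\Lambda}{V(y,s)}\leq\frac{C\Lambda}{vs^3},
\end{equation}
with corresponding bounds for higher derivatives. Split the integral \eqref{potential} into the parts inside and outside $B(y,s/2)$. Then \eqref{green2}, \eqref{mass} and \eqref{hess} give $1-|\nabla z|^2(y)\leq C\Lambda/(vs)$. In particular, $|\nabla z|(y)\geq\frac12$ if $r_0$ is large. Next, $R_{abc}{}^d\nabla_dz$ is a skew-symmetrization of $\nabla^3z$, and on a Ricci-flat 4-manifold its norm is $\frac12|\Rm||\nabla z|$. This bounds $\Rm$ on a ball of radius comparable to $s$, and elliptic estimates bound its derivatives. Thus \eqref{decay} holds wherever $s\geq\rho$.

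\emph{Step 2: growth of $z$.} Let $B_j=\bar B(x_j,8L\rho)$. By \eqref{cover}, $s\geq4\rho$ outside $\bigcup B_j$. These balls cannot cover a minimizing segment of length greater than $16Ln\rho$. So for $R\geq C\rho$, every ball $B(x,R)$ contains a point where $|\nabla z|\geq\frac12$. Apply the gradient estimate, and the resulting Harnack inequality, to $\sup_{B(x,2R)}z-z$. This gives
\begin{equation}\label{growth}
\sup_{B(x,2R)}z\geq z(x)+cR\qquad(R\geq C\rho).
\end{equation}

\emph{Step 3: transport.} Starting at $x$, follow the flow of $\nabla z$. Whenever the current point lies in some $B_j$, use \eqref{growth} to jump a distance at most $C\rho$, to a point where $z>\max_{B_j}z$. This is possible because $|\nabla z|\leq1$. Since $z$ always increases, there are at most $n$ jumps. Each changes $V(\cdot,\rho)$ by at most a universal factor.

Let $y(t)$, $0\leq t\leq T$, be a segment of the flow. Along it, $dz/dt\geq\frac14$ and $s\geq c\min_j\max\{\rho,|z-z(x_j)|\}$. By \eqref{hess},
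\[
\int_0^T\sup_{B(y(t),\rho)}|\nabla^2z|\,dt\leq C\Big(\frac{\Lambda}{v\rho}\Big)^{1/2}<\log2
\]
if $r_0$ is large. The backward flow therefore maps $B(y(T),\rho/2)$ into $B(y(0),\rho)$. It preserves volume, since $z$ is harmonic. Thus $V(y(0),\rho)\geq V(y(T),\rho)/16$.

The last segment runs to infinity, where $V(\cdot,\rho)\geq c\rho^3$ by comparison with the model. This proves the claim.
\end{proof}

\begin{remark}
The use of the gradient flow of a harmonic function to compare distant balls is due to Kapovitch and Wilking \cite{KW}.
\end{remark}

\subsection{Cores}
For the rest of the paper, $(M_i,g_i)$ is a sequence of AF instantons, each homeomorphic to $\R^2\times S^2$, with $\beta_i=1$, $m_i\leq\Lambda$ and $\theta_i\to0$. By Lemma \ref{periodic} and \eqref{energy}, $\theta_i>0$. We pass to subsequences freely, and often omit the index $i$. Constants do not depend on $i$.

\begin{lemma}\label{cores}
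There are points $p^1_i,\dots,p^l_i\in M_i$, with $l\geq1$ and with mutual distances tending to infinity, such that
\begin{equation}\label{scale}
s(x)\geq c\big(1+\min_jd(x,p^j)\big).
\end{equation}
Each sequence $(M_i,g_i,p^j_i)$ converges smoothly to a non-flat instanton $N^j$, whose curvature is $O(r^{-5/2})$.
\end{lemma}

\begin{proof}
First, $s$ is bounded below. Otherwise, rescale at a minimum of $s$. Lemma \ref{volume} and Bishop-Gromov give $V(x,t)\geq ct^4$ for $t\leq r_0$, so we obtain a non-flat limit with Euclidean volume growth. This contradicts Lemma \ref{noALE}.

For any $x$, there is $y\in\bar B(x,s(x))$ with $|\Rm|(y)=s(x)^{-2}$. By \eqref{decay}, $s(y)\leq\max\{r_0,Cs(x)^{4/5}\}$. This is at most $s(x)/2$ if $s(x)$ exceeds some constant $r_1$. By iteration, every $x$ lies within $2s(x)$ of $\{s\leq r_1\}$. By \eqref{cover}, this set lies within bounded distance of those $x_j$ which belong to it. Group these $x_j$ into clusters of bounded diameter and divergent separation, and pick one point $p^j$ from each cluster. This gives \eqref{scale}. The limits are non-flat since $s(p^j)\leq r_1$, and their curvature decays by \eqref{decay}.
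\end{proof}

We call the $p^j$ \emph{cores}. Let $p$ be a core at which $z$ is largest, and normalize $z(p)=0$. If $l\geq2$, let $q\neq p$ be a core at which $z$ is smallest. Everything proved about $p$ in this section also holds for $q$, on replacing $z$ by $-z$.

\subsection{Comparison with the model}
Fix any sequence $r_i\to\infty$. Let $\Sigma_i$ be the slice $\{x^3=0\}$ of the model, so that the model is $\Sigma_i\times\R$. For large $Z$, the level set $\{z=Z\}$ is a graph over $\Sigma_i$. Choose $Z_i\geq ir_i$ so large that, near this level set and after rescaling by $r_i$, the differences $g_i-g_0$ and $dz-dx^3$ tend to zero uniformly, with all derivatives.

Let $Y=\nabla z/|\nabla z|^2$. For $\sigma\in\Sigma_i$, take the integral curve of $Y$ through the point of $\{z=Z_i\}$ above $\sigma$, and let $F_i(\sigma,t)$ be its point with $z=t$. Suppose that $s\geq R$ on this curve between the heights $t$ and $Z_i$, where $r_0\leq R\leq r_i$. Then at $(\sigma,t)$,
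\begin{equation}\label{chart}
|\partial^k(F_i^*g_i-g_0)|\leq C_kR^{-k}\big(R^{-1/2}+o(1)\big).
\end{equation}
Indeed, $F_i^*g_i=|\nabla z|^{-2}dt^2+g_t$, where $\partial_tg_t$ is the pull-back of $\mathcal L_Yg_i$. By \eqref{decay}, $|\nabla^k\mathcal L_Yg_i|\leq Cs^{-3/2-k}$. By \eqref{scale}, $\int s^{-3/2-k}dz\leq CR^{-1/2-k}$ along the curve. So \eqref{chart} follows from Gr\"onwall's inequality and induction on $k$.

Since $s\geq cz$, there is a constant $R_1$ such that $F_i$ is a diffeomorphism from $\Sigma_i\times[R_1,Z_i]$ onto $\{R_1\leq z\leq Z_i\}$ which changes lengths by at most a factor $2$. By \eqref{growth}, there is $\sigma_i$ such that $F_i(\sigma_i,R_1)$ is at bounded distance from $p$. Let $\rho_i$ be the distance of $\sigma_i$ from the rotation axis.

\begin{lemma}\label{axis}
The sequence $\theta_i\rho_i$ is bounded. Moreover, $V(p,R)\leq CR^3$ for all $R\geq1$.
\end{lemma}

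\begin{proof}
For $2R_1\leq R\leq r_i$, the point $F_i(\sigma_i,R)$ is within $CR$ of $p$. So $V(p,R)$ is uniformly comparable to $V_0(\sigma_i,R)$. The element $\gamma^n$ moves a lift of $\sigma_i$ by
\[
\big(n^2+4\rho_i^2\sin^2(n\theta_i/2)\big)^{1/2}.
\]
If $\theta_i\rho_i\to\infty$ along a subsequence, the minimum of this over $n\neq0$ tends to infinity, because $\theta_i\to0$. The limit at $p$ would then have Euclidean volume growth, contradicting Lemma \ref{noALE}. Hence the displacement is at most $C|n|$, which gives $V_0(\sigma_i,R)\leq CR^3$. Since $r_i$ was arbitrary, the volume bound holds for all $R$.
\end{proof}

Assume now that $\theta_i\rho_i$ converges, and that $\theta_ir_i\to B\in[0,\infty]$. Move the origin of $\R^4$ to a lift of $(\sigma_i,0)$, and rescale by $r_i$. The groups $\la\gamma\ra$ converge to a connected group $H$ of Euclidean motions. The $H$-orbit of the origin is a curve $\mathcal C$, and there are three cases.
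\begin{enumerate}
\item If $B=0$, then $H$ is the group of translations along a line $\mathcal C$.
\item If $0<B<\infty$, then $H$ is the screw motion group generated by $\partial_\tau+B\partial_\varphi$, where $\varphi$ is the angle about the rotation axis. The curve $\mathcal C$ is a helix or a line.
\item If $B=\infty$, then $H=\R\times SO(2)$ is generated by $\partial_\tau$ and $\partial_\varphi$, and $\mathcal C$ is the $\tau$-axis. The quotient $\R^4/H$ is a half-plane, with $\mathcal C$ on its boundary.
\end{enumerate}

\begin{lemma}\label{limit}
The spaces $(M_i,r_i^{-2}g_i,p_i)$ converge to $(\R^4/H,\mathcal C)$ in the pointed Gromov-Hausdorff sense. Let $\mathcal S\subset\R^4$ be the preimage of the lines in the $x^3$-direction through the limits of the cores. On each compact subset of $\R^4\setminus\mathcal S$, the rescaled lifts of $F_i$ are eventually defined and converge to the quotient map, and the pulled-back metrics converge smoothly to $g_0$.
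\end{lemma}

\begin{proof}
By \eqref{decay} and \eqref{scale}, the average of $1-|\nabla z|^2$ over $B(p,Rr_i)$ tends to zero for each $R$. By Cheeger and Colding \cite{CC}, any limit splits as $X'\times\R$, with the limit of $z/r_i$ as the second coordinate. By \eqref{chart}, $F_i$ is asymptotically an isometry on $\{z\geq\delta r_i\}$ for each $\delta>0$. So $X'$ is the limit of the rescaled $\Sigma_i$. As $F_i(\sigma_i,\delta r_i)$ is within $C\delta r_i$ of $p$, the first assertion follows.

An integral curve of $Y$ on which $s\geq\delta r_i$ converges to a unit speed curve whose second coordinate has unit speed, that is, to a vertical segment. By \eqref{scale}, it can be continued with such a bound on $s$ as long as this segment avoids the limits of the cores. Now apply \eqref{chart} with $R=\delta r_i$.
\end{proof}

\subsection{The cores are Taub-NUT}
We use two results of Chen and Li \cite[Theorems 1.2, 1.4 and 1.6]{CL}, in the case of circle fibres; the first extends work of Minerbe \cite{Min}. Let $N$ be a complete Ricci-flat 4-manifold with $|\Rm|=O(r^{-5/2})$ and asymptotic cone $\R^3$.
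\begin{enumerate}
\item[(a)] The end of $N$ is a circle bundle over $\R^3\setminus B$, and for every $\delta>0$ the metric is $dx^2+\vartheta^2+O(r^{-1+\delta})$. Here $\vartheta$ is a connection form with $d\vartheta=O(r^{-2+\delta})$.
\item[(b)] If $N$ is homeomorphic to $\R^4$, then it is Taub-NUT.
\end{enumerate}

\begin{lemma}\label{TN}
We have $l\leq2$, and each $N^j$ is Taub-NUT. If $l=2$, their orientations are opposite.
\end{lemma}

\begin{proof}
Let $N$ be the limit at $p$. Each asymptotic cone of $N$ arises in Lemma \ref{limit} from a sequence $r_i$ which diverges so slowly that $B=0$. It is therefore $\R^3$, and (a) applies. The cross-section of the end is a circle bundle over $S^2$ which embeds in $S^4$. Non-trivial lens spaces do not embed in $S^4$, so it is $S^2\times S^1$ or $S^3$.

Suppose that it is $S^2\times S^1$. The geodesic loop at $\sigma_i$ representing $\gamma$ has bounded length. For fixed large $R$, its image under $F_i(\cdot,R)$ converges to a loop in $N$. By \eqref{chart}, this loop generates the local fundamental group, so it represents the fibre. The spin holonomies of the images at the heights $R$ and $Z_i$ differ, up to conjugation, by at most $C\int_R^\infty t^{-5/2}dt$. At height $Z_i$ the eigenvalues are $e^{\pm i\theta/2}+o(1)$, which tend to $1$. So the spin structure of $N$ is periodic. As the bundle is trivial, we can write $\vartheta=d\tau+O(r^{-1+\delta})$. By Lemma \ref{periodic}, $N$ is flat, a contradiction.

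The cross-section is thus a locally flat $S^3\subset S^4$. By the topological Schoenflies theorem, $N$ is homeomorphic to $\R^4$, and by (b) it is Taub-NUT. The same argument applies to $q$. On Taub-NUT, one of the integrals $\int|W^\pm|^2$ is $8\pi^2$ and the other is $0$. The remaining assertions therefore follow from \eqref{energy}.
\end{proof}

\section{Uniqueness}\label{sec:unique}

Orient $M$ so that $W^+\neq0$ on the Taub-NUT limit at $p$. On that space, $W^+$ has eigenvalues $2\lambda,-\lambda,-\lambda$, where $\lambda>0$ and $r^3\lambda$ has a positive limit at infinity, cf.\ \cite{BGL}. If $q$ is present, then $W^+\to0$ at bounded distance from it.

\subsection{Estimates for the self-dual Weyl tensor}
Put
\[
d=d(p,\cdot),\qquad A(R)=\max_{\{d=R\}}|W^+| .
\]
The point of the next lemma is that it holds across $q$, where $W^-$ is not small.

\begin{lemma}\label{weyl}
There is $R_2$ such that, for large $i$ and all $R\geq R_2$,
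\begin{equation}\label{outer}
|W^+|\leq C(R/d)^2A(R)\qquad\text{on }\{d\geq R\}.
\end{equation}
Moreover, if $|W^+|\leq K\leq\rho^{-2}$ on a ball $B(x,\rho)$, then $|\nabla W^+|(x)\leq CK/\rho$.
\end{lemma}

\begin{proof}
Define $\phi(x)=\int_{\{d\geq R_2\}}G(x,\cdot)|W^+|$. By \eqref{green2} and Lemmas \ref{volume} and \ref{axis}, the integral of $G(x,\cdot)$ over a ball of radius $\rho\geq1$ about a core is at most $C\rho^2$, for every $x$. The region at distance between $\rho$ and $2\rho$ from the set of cores thus contributes at most $C\rho^{-1/2}$ to $\phi$. The contribution of $B(q,R_2)$ tends to zero as $i\to\infty$. Hence $\phi\leq\kappa:=CR_2^{-1/2}$ for large $i$.

Let $b=(\kappa+\phi)^{1/3}G(p,\cdot)^{2/3}$. By concavity of the weighted geometric mean,
\[
\Delta b\leq-\frac{|W^+|}{6\kappa}\,b\qquad\text{on }\{d>R_2\}.
\]
The Weitzenb\"ock formula and the refined Kato inequality of Gursky and LeBrun \cite{GL} show that $u=|W^+|^{1/3}$ satisfies $\Delta u\geq-C|W^+|u$ wherever $u>0$. So if $R_2$ is large, $u/b$ has no positive local maximum in $\{d>R_2\}$. By \eqref{green}, $b$ is uniformly comparable to $d^{-2/3}$. On each $M_i$ we have $u=O(d^{-1})$, so $u/b\to0$ at infinity. This proves \eqref{outer}.

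For the second assertion, recall that $\Delta W^+=W^+*W^+$. Commuting $\nabla$ with $\Delta$ on $\operatorname{End}\Lambda^2_+$ involves only the Ricci tensor, the curvature $W^+$ of $\Lambda^2_+$, and its divergence, which vanishes. Hence, on the ball,
\[
\Delta|\nabla W^+|\geq-CK|\nabla W^+|,\qquad \Delta|W^+|^2\geq2|\nabla W^+|^2-CK^3 .
\]
Integrating the second inequality against a cutoff function bounds the mean of $|\nabla W^+|^2$ over $B(x,\rho/2)$ by $CK^2/\rho^2$. The mean value inequality, applied to the first, completes the proof.
\end{proof}

By \eqref{outer} and real analyticity, $A(R)>0$ for $R\geq R_2$. Also, $|W^+|\leq Cd^{-2}$, so the gradient estimate applies with $\rho$ comparable to $d$.

\subsection{Weyl fields on flat space}
By a \emph{Weyl field} we mean a divergence free tensor $\psi_{abcd}$ on a domain in $\R^4$ with the algebraic symmetries of $W^+$. Its components are harmonic. Given a splitting $\R^4=\R^3\times\R$, it can be written as a trace-free symmetric $3\times3$ matrix satisfying
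\[
\Div\psi=0,\qquad \curl\psi=\pm\partial_\tau\psi .
\]
The \emph{Coulomb field} of the line $\{x=0\}$ is $\psi^0_{ij}=(3x_ix_j-r^2\delta_{ij})/r^5$. Its determinant is nowhere zero.

\begin{lemma}\label{liouville}
Let $\psi$ be a Weyl field on $\{x\neq0\}$ which is periodic in $\tau$ and satisfies $|\psi|\leq C(r^{-7/2}+r^{-2})$. Then $\psi$ is a constant multiple of $\psi^0$.
\end{lemma}

\begin{proof}
Put $v_i=\psi_{ij}x^j$ and $f=v\cdot x$. Then $\Div v=0$, $\curl v=\pm\partial_\tau v$, and $f$ is harmonic, with $|f|\leq C(r^{-3/2}+1)$. By the maximum principle, a spherical harmonic coefficient of $f$ of degree $n\geq1$ is bounded by $\delta(r^{-n-1}+r^n)$ for every $\delta>0$, and so vanishes. Thus $f=f(r,\tau)$. The flux of $v$ through spheres is independent of $r$, so $f=c(\tau)/r$. Harmonicity and periodicity make $c$ constant.

After subtracting a multiple of $\psi^0$, we have $f=0$. Then $v$ is tangent to the spheres, and its divergence and curl on each sphere vanish. So $v=0$. Now $\psi$ is a trace-free, divergence free symmetric tensor on each sphere. Such a tensor on $S^2$ is zero.
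\end{proof}

\begin{lemma}\label{helix}
Let $\mathcal C$ be an orbit of $\zeta=\partial_\tau+B\partial_\varphi$, where $B\neq0$, and let $\psi$ be a $\zeta$-invariant Weyl field on $\R^4\setminus\mathcal C$. Suppose that for some $y_0\in\mathcal C$, $\delta_j\to0$ and $a_j>0$, the fields $\psi(y_0+\delta_j\,\cdot\,)/a_j$ converge to a non-zero multiple of the Coulomb field of the tangent line. Then $\mathcal C$ is a straight line.
\end{lemma}

\begin{proof}
Let $X^a$ be the position vector of $\R^4$. For constant vectors $y,w$, the 2-form $\psi_{abcd}(X-y)^cw^d$ is self-dual and divergence free, hence closed. Write its integral over a 2-sphere linking $\mathcal C$ as $\la Q(y),w\ra$. Then $Q(y)=P+Zy$, where $P$ is a constant vector and $Z$ is a constant self-dual skew endomorphism.

The vector field $Q$ commutes with $\zeta=e_\tau+BJy$, where $J$ generates the rotations of the $x^1x^2$-plane. This means that $[Z,J]=0$ and $Ze_\tau=BJP$. By the first equation, $Z$ is a multiple of $dx^1\wedge dx^2\pm dx^3\wedge d\tau$. The two sides of the second equation are then orthogonal, so $Z=0$ and $JP=0$. Thus $Q$ is orthogonal to the $x^1x^2$-plane.

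For the Coulomb field, $Q(0)$ is tangent to the line, by rotational symmetry. It is non-zero because $\psi^0_{ij}x^j=2x_i/r^3$ has non-zero flux. Computing on spheres of radius $\delta_j$, we see that $Q(y_0)/(a_j\delta_j^3)$ converges to a non-zero multiple of $\zeta(y_0)$. Hence $Jy_0=0$, and $\mathcal C$ is a line.
\end{proof}

\begin{remark}
The integrals $Q$ are Penrose's charges of a linearized gravitational field \cite{PR}. Lemma \ref{helix} is a form of the principle that a point mass moves along a geodesic.
\end{remark}

\subsection{Wu's condition}

\begin{lemma}\label{wu}
For large $i$, we have $\det W^+>0$ everywhere on $M_i$.
\end{lemma}

\begin{proof}
Consider the inequality
\begin{equation}\label{doubling}
A(2R)\geq2^{-7/2}A(R).
\end{equation}
Enlarge $R_2$ so that it holds strictly on the Taub-NUT limit for all $R\geq R_2$.

Suppose first that $r_i\to\infty$ and that \eqref{doubling} holds on $M_i$ for $R_2\leq R\leq r_i$. Iterating it, and using \eqref{outer}, we get
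\[
\frac{|W^+|}{A(r_i)}\leq C\Big(\Big(\frac{r_i}d\Big)^{7/2}+\Big(\frac{r_i}d\Big)^2\Big)\qquad\text{on }\{d\geq R_2\}.
\]
Pass to the limit of Lemma \ref{limit}. By the gradient estimate in Lemma \ref{weyl}, the eigenvalues of $W^+/A(r_i)$ converge locally uniformly away from $p$. This includes uniform convergence near $q$.

By Lemma \ref{limit} and elliptic estimates, the pull-backs of $W^+/A(r_i)$ converge on $\R^4\setminus\mathcal S$ to an $H$-invariant Weyl field $\psi$ with these limiting eigenvalues. The set $\mathcal S$ consists of at most two surfaces. In the case $B=\infty$ this uses that $q$, if it has a limit, converges to the boundary of the half-plane, which is Lemma \ref{limit} applied to $q$. Surfaces in $\R^4$ are removable for bounded harmonic functions. So $\psi$ extends to a Weyl field on $\R^4\setminus\mathcal C$. Writing $d$ also for the distance to $\mathcal C$, and $a(t)=\max_{\{d=t\}}|\psi|$, we have
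\[
|\psi|\leq C(d^{-7/2}+d^{-2}),\qquad a(1)\geq1 .
\]

We claim that $\mathcal C$ is a line. Only the case $0<B<\infty$ needs an argument. For small $t$, the level sets $\{d=t\}$ are regular, so $a(t)=\lim A(tr_i)/A(r_i)$. Hence $\psi$ inherits \eqref{outer} and \eqref{doubling} at small scales. As $\delta\to0$, the fields $\psi(\delta\,\cdot\,)/a(\delta)$ therefore subconverge to a Weyl field satisfying the bound of Lemma \ref{liouville}. By $H$-invariance, this limit is non-zero and invariant under translations along the tangent line. It is thus a non-zero multiple of the Coulomb field, and the claim follows from Lemma \ref{helix}.

In all three cases $H$ now contains a non-trivial translation along the line $\mathcal C$. By Lemma \ref{liouville}, $\psi$ is a non-zero multiple of $\psi^0$. Consequently,
\begin{equation}\label{conclusion}
\frac{A(2r_i)}{A(r_i)}\to\frac18,\qquad\text{and}\qquad \det W^+\neq0\ \text{ on }\{d=r_i\}\text{ for large }i .
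\end{equation}

Suppose that, for infinitely many $i$, \eqref{doubling} fails at some $R\geq R_2$. Let $r_i\geq R_2$ be the first radius at which equality holds. By the convergence to Taub-NUT, $r_i\to\infty$, and we contradict \eqref{conclusion}. So for large $i$, \eqref{doubling} holds for all $R\geq R_2$. Thus \eqref{conclusion} applies, along a subsequence, to every sequence $r_i\to\infty$.

Finally, suppose that $\det W^+(x_i)=0$ for infinitely many $i$. If $d(x_i)$ is bounded, this contradicts the convergence to Taub-NUT. Otherwise it contradicts \eqref{conclusion}, with $r_i=d(x_i)$. So $\det W^+$ has no zeros for large $i$. It is positive at $p$, and therefore everywhere.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
If the theorem fails for some $\Lambda$, there is a sequence $(M_i,g_i)$ as above, no member of which is Kerr. By Lemma \ref{wu}, some member $(M,g)$ has $\det W^+>0$.

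The largest eigenvalue $\alpha$ of $W^+$ is then positive and simple. Let $\hat g=\alpha^{2/3}g$. Since $M$ is simply connected, there is a global eigenform $\omega$ for $\alpha$ with $|\omega|_{\hat g}^2=2$. With respect to $\hat g$, it satisfies the Wu-LeBrun inequality
\[
3\,d(\omega\wedge\hat\star\,d\omega)\geq\hat\star\Big(\frac12|\hat\nabla\omega|^2+3|d\omega|^2\Big);
\]
see \cite[Section 2]{BGL}, and \cite{AA} for the underlying identity. We integrate it against a cutoff function, as in \cite{CD}. Let $\chi=1$ inside $\{r=R\}$ and $\chi=0$ outside $\{r=2R\}$, with $|d\chi|_g\leq C/R$. Multiply by $\chi^2$, integrate by parts, and use $|\omega\wedge\hat\star\,d\omega|=|d\omega|$. This gives
\[
\int_M\chi^2|\hat\nabla\omega|^2\,d\mathrm{vol}_{\hat g}\leq6\int_M|d\chi|^2_{\hat g}\,d\mathrm{vol}_{\hat g}=6\int_M\alpha^{2/3}|d\chi|_g^2\,d\mathrm{vol}_g .
\]
The right side is $O(R^{-1})$, because $\alpha=O(r^{-3})$ and the volume growth is cubic. Hence $\hat g$ is K\"ahler, and $g$ is Hermitian. It is not K\"ahler, since $W^+\neq0$.

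By Li's classification \cite{Li}, which builds on \cite{BG}, a Hermitian non-K\"ahler instanton with non-Euclidean volume growth is Kerr, Chen-Teo, Taub-bolt or reversed Taub-NUT. Of these, only Kerr is homeomorphic to $\R^2\times S^2$. This contradiction proves the theorem. \qed

\end{document}
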